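# Cohen–Macaulay filtrations on regular holonomic $\mathcal D$-modules

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that every regular holonomic $\mathcal D$-module on a smooth complex algebraic variety has a good filtration whose graded module is Cohen–Macaulay. The graded module can even be chosen to be a successive extension of graded modules of pure Hodge modules.

## Introduction

Let $X$ be a smooth complex algebraic variety of dimension $n$ and let $M$ be a holonomic $\mathcal D_X$-module. The sheaves $\mathcal Ext^i(M,\mathcal D_X)$ vanish for $i\ne n$. A good filtration $F$ of $M$ is called *Cohen–Macaulay* if this vanishing persists after grading, that is, if $\operatorname{gr}^FM$ is a Cohen–Macaulay sheaf on $T^*X$. This is the condition under which the filtered dual of $(M,F)$ is again a single filtered module. Does every holonomic module have such a filtration?

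Two general results are known. One can always choose $F$ so that $\operatorname{gr}^FM$ is pure of dimension $n$ [Bj, App. IV], which settles the case $n=1$. In any dimension, M. Saito proved that the Hodge filtration of a Hodge module is Cohen–Macaulay [Sa88, 5.1.13]. But a simple module underlies a Hodge module only if its local system carries a polarized variation of Hodge structure, which already fails for every non-unitary local system of rank one.

We answer the question for all regular holonomic modules. Regularity is meant in the algebraic sense, so these are the modules attached to arbitrary algebraically constructible perverse sheaves. Call a graded $\operatorname{gr}\mathcal D_X$-module *of Hodge type* if it has a finite filtration by graded submodules whose quotients have the form $\operatorname{gr}^FS$, with $S$ a polarizable pure complex Hodge module. The next three statements are proved in §4.

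**Main Theorem 1 (Cohen–Macaulay filtrations).** *Every regular holonomic $\mathcal D_X$-module has a Cohen–Macaulay good filtration, defined globally on $X$.*

**Main Theorem 2 (Degeneration to Hodge modules).** *Every regular holonomic $\mathcal D_X$-module $M$ has a good filtration $F$ such that $\operatorname{gr}^FM$ is of Hodge type.*

**Corollary.** *Let $(M,F)$ be as in Main Theorem 2.*

1. *The characteristic cycle of $M$ is that of a polarizable pure complex Hodge module.*
2. *If $X$ is projective and $\mathscr L$ is an ample line bundle, then for every $p$*
$$\mathbb H^i(X,\operatorname{gr}^F_p\mathrm{DR}\,M\otimes\mathscr L)=0\quad(i>0),\qquad \mathbb H^i(X,\operatorname{gr}^F_p\mathrm{DR}\,M\otimes\mathscr L^{-1})=0\quad(i<0).$$

**Remarks.**

1. We associate the question with J.-E. Björk's homological study of filtered modules, but we have not located its first appearance in print. We do not treat irregular modules, for which it remains open as far as we know.

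2. The commutative analogue is false. Let $Z\subset\mathbb P^N$ be an abelian surface meeting the hyperplane at infinity in a smooth curve $C$. Then $\mathbb C[Z\setminus C]$ is a Cohen–Macaulay module over the polynomial ring, filtered by degree. The Rees module of a Cohen–Macaulay good filtration would define a line bundle on $Z$, trivial off $C$, all of whose twists have $H^1=0$. One of these twists is $\mathcal O_Z$, a contradiction.

3. P. Bressler, M. Saito and B. Youssin [BSY] showed that the de Rham complex of a Cohen–Macaulay filtered holonomic module is *filtered perverse*. Hence every algebraically constructible perverse sheaf over $\mathbb C$ is represented by such a complex.

4. Main Theorem 2 extends to $\mathcal D$-modules the principle that flat bundles degenerate to variations of Hodge structure, due to C. Simpson [Si92] and, for quasi-projective varieties, to T. Mochizuki [Mo]. For flat bundles, possibly logarithmic, the corresponding filtration was constructed in [Si10, La14, LSZ]. The twistor $\mathcal D$-modules of C. Sabbah give another degeneration to a Higgs sheaf. Its support need not be conical [Sab, §1.2], so in general it does not come from a filtration.

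The proof has three steps. A simple module $M$ is the image of a map $\iota_!L\to\iota_*L$, where $L$ is a connection. After a finite covering, we degenerate a logarithmic lattice of $L$ to an extension of graded variations of Hodge structure (§3). This gives good filtrations on $\iota_!L$ and $\iota_*L$. The map between them need not be strict, and the main difficulty is to control its image. To do so, we present the Rees module of the lattice, modulo any power of the Rees variable, by means of variations of mixed Hodge structure and a map that respects $F$ but not the rest of the structure (§2). Maps of this kind are handled by a flatness property of projective generators in the category of mixed Hodge modules (§1).

## 0. Preliminaries

### 0.1. Rees modules

Filtrations $F$ are increasing. For a filtered object $M$ we put $RM=\bigoplus_pF_pM\,z^p$, so that $RM/zRM=\operatorname{gr}M$. We write $R_X=R\mathcal D_X$. Good filtrations of $M$ correspond to coherent graded $R_X$-modules $\mathcal M$ without $z$-torsion, equipped with an identification $\mathcal M/(z-1)\mathcal M=M$. We use three elementary facts:

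- restriction to $z=1$ is exact on graded modules;
- a graded map between modules without $z$-torsion is determined by its restriction to $z=1$;
- a coherent graded module on which $z$ is surjective is zero.

We pass freely between left and right modules, and omit the shifts of $F$ that depend only on dimensions.

### 0.2. Complex mixed Hodge modules

Let $\mathrm{MHM}(X)$ be the complexification of M. Saito's category of algebraic mixed Hodge modules with real coefficients. An object is a real mixed Hodge module with an endomorphism of square $-1$, and its underlying filtered $\mathcal D_X$-module is the $i$-eigenspace. For $X$ a point we get the category $\mathrm{MHS}$ of complex mixed Hodge structures. We write $\operatorname{Hom}_{\mathcal D}$ and $\operatorname{Ext}_{\mathcal D}$ for the groups computed between underlying $\mathcal D$-modules. We recall the following from [Sa88, Sa90].

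**(H1)** The category $\mathrm{MHM}(X)$ is abelian and its objects have finite length. The forgetful functor to $\mathcal D_X$-modules is exact and faithful, and $M\mapsto RM$ is exact. Simple objects are pure, and their underlying $\mathcal D_X$-modules are simple (use [De87, 1.13]).

**(H2)** For $H\in\mathrm{MHS}$ and $M\in\mathrm{MHM}(X)$ there is an object $H\otimes M$, with $R(H\otimes M)=RH\otimes_{\mathbb C[z]}RM$. Direct images commute with $H\otimes-$.

**(H3)** The spaces $\operatorname{Ext}^i_{\mathcal D}(M,N)$ carry natural mixed Hodge structures. Morphisms $H\otimes M\to N$ in $\mathrm{MHM}(X)$ correspond to morphisms $H\to\operatorname{Hom}_{\mathcal D}(M,N)$ in $\mathrm{MHS}$. Every morphism from the unit object to $\operatorname{Ext}^1_{\mathcal D}(M,N)$ is the class of an extension in $\mathrm{MHM}(X)$.

Property (H3) comes from the adjunction formulas and the vanishing of $\operatorname{Ext}^2$ in $\mathrm{MHS}$; see [Sa90b, §2]. It implies that evaluation and composition are morphisms of Hodge objects. In particular an element of $F_0\operatorname{Hom}_{\mathcal D}(M,N)$ is a filtered map, although it need not be strict.

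### 0.3. Universal extensions

Let $M,S_1,\dots,S_r\in\mathrm{MHM}(X)$. The identity maps of the spaces $\operatorname{Ext}^1_{\mathcal D}(M,S_i)$ define the *universal extension*
$$0\to\bigoplus_i\operatorname{Ext}^1_{\mathcal D}(M,S_i)^\vee\otimes S_i\to M'\to M\to0 .$$
By (H3) it lifts to $\mathrm{MHM}(X)$. By construction, the maps $\operatorname{Ext}^1_{\mathcal D}(M,S_i)\to\operatorname{Ext}^1_{\mathcal D}(M',S_i)$ are zero.

### 0.4. Successive extensions

Consider a class of nonzero objects in an abelian category, such that every nonzero morphism between two of them is an isomorphism. Their finite successive extensions form a full subcategory stable under kernels, cokernels and extensions. Its simple objects are the given ones (C. M. Ringel [Ri, 1.2]).

## 1. Filtered maps between mixed Hodge modules

**Proposition 1.1.** *Let $M_0,M_1,M_2\in\mathrm{MHM}(X)$, let $\varphi\in F_0\operatorname{Hom}_{\mathcal D}(M_1,M_0)$ and $\psi\in F_0\operatorname{Hom}_{\mathcal D}(M_2,M_0)$, and let $k\ge1$. Denote by $\mathcal J$ the image of*
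$$\psi:RM_2\longrightarrow RM_0\big/\big(\varphi(RM_1)+z^kRM_0\big).$$
*Then $\mathcal J/z\mathcal J$ is of Hodge type.*

### 1.a. A projective generator

Choose simple objects $S_1,\dots,S_r$ of $\mathrm{MHM}(X)$ whose underlying $\mathcal D_X$-modules are pairwise non-isomorphic and include all composition factors of the $M_j$. Let $\mathcal P$ be the category of holonomic modules with composition factors among the $S_i$. Let $\mathcal P_m$ be the abelian subcategory of modules of Loewy length at most $m$.

The following construction is modelled on those of R. Hain [Ha] and of P. Eyssidieux and C. Simpson [ES] for local systems.

**Lemma 1.2.** *For every $m\ge1$ there is an object of $\mathrm{MHM}(X)$ whose underlying $\mathcal D_X$-module is a projective cover of $\bigoplus S_i$ in $\mathcal P_m$.*

*Proof.* Let $\widehat P$ be the projective cover of $\bigoplus S_i$ among pro-objects of $\mathcal P$. It exists by the dual of the existence of injective hulls in a locally finite category [Ga, Chap. II]. Put $P_m=\widehat P/\operatorname{rad}^m\widehat P$, so that $P_1=\bigoplus S_i$. We have $\operatorname{Hom}(P_m,S_i)=\operatorname{Hom}(\widehat P,S_i)$ and $\operatorname{Ext}^1(\widehat P,S_i)=0$. Hence the connecting maps
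$$\operatorname{Hom}(\operatorname{rad}^m\widehat P/\operatorname{rad}^{m+1}\widehat P,\,S_i)\longrightarrow\operatorname{Ext}^1(P_m,S_i)$$
are bijective. This says that $P_{m+1}$ is the universal extension of $P_m$ by the $S_i$. By induction and §0.3, each $P_m$ has finite length and lifts to $\mathrm{MHM}(X)$. It is projective in $\mathcal P_m$, because $\operatorname{Hom}(P_m,-)=\operatorname{Hom}(\widehat P,-)$ on that category. ∎

Fix $m$ such that the $M_j$ lie in $\mathcal P_m$, and let $P$ be given by the lemma. Then $A=\operatorname{End}_{\mathcal D}(P)$ is a finite-dimensional algebra in $\mathrm{MHS}$. The functor $-\otimes_AP$ is an equivalence from finite-dimensional right $A$-modules to $\mathcal P_m$. Its inverse is $N\mapsto H_N=\operatorname{Hom}_{\mathcal D}(P,N)$. If $N$ is a mixed Hodge module, $H_N$ is an $A$-module in $\mathrm{MHS}$.

### 1.b. Flatness

For a graded right $RA$-module $Q$, put $\Theta(Q)=Q\otimes_{RA}RP$. This is a graded $R_X$-module.

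**Lemma 1.3.**

1. *If $N\in\mathrm{MHM}(X)$ has its underlying module in $\mathcal P_m$, then $\Theta(RH_N)=RN$ and $\operatorname{Tor}^{RA}_i(RH_N,RP)=0$ for $i>0$.*
2. *The functor $\Theta$ is exact on finite-dimensional graded modules. If such a module $Q$ is killed by $z$, then $\Theta(Q)$ is of Hodge type.*

*Proof.* (1) The bar complex
$$\cdots\to H_N\otimes A\otimes A\otimes P\to H_N\otimes A\otimes P\to H_N\otimes P\to N\to0$$
is a complex in $\mathrm{MHM}(X)$. It is exact, since its underlying complex is obtained from the bar resolution of $H_N$ by the exact functor $-\otimes_AP$. By (H1) it stays exact after applying $R$. By (H2), the result is $\Theta$ applied to the bar resolution of $RH_N$ over $RA$ relative to $\mathbb C[z]$, augmented by $RN$. This resolution consists of free $RA$-modules, because $RH_N$ and $RA$ are free over $\mathbb C[z]$. This proves (1).

(2) The spaces $H_{S_i}$ are one-dimensional, and they are the simple $A$-modules. The action on them is a surjective morphism $A\to\mathbb C^r$ of algebras in $\mathrm{MHS}$, with nilpotent kernel. So $RA\to\mathbb C[z]^r$ is surjective with nilpotent kernel. It follows that every finite-dimensional graded $RA$-module is a successive extension of shifts of the modules $T_i=RH_{S_i}/zRH_{S_i}$. By (1),
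$$\Theta(T_i)=\operatorname{gr}S_i,\qquad \operatorname{Tor}_1^{RA}(T_i,RP)=\ker(z:RS_i\to RS_i)=0 .$$
Both assertions follow by induction on the length, since a shift of $\operatorname{gr}S_i$ is the graded module of a Tate twist of $S_i$. ∎

### 1.c. Proof of Proposition 1.1

Composition with $\varphi$ and $\psi$ gives filtered $A$-linear maps $H_{M_1}\to H_{M_0}$ and $H_{M_2}\to H_{M_0}$. Applying $\Theta\circ R$ to them gives back $\varphi$ and $\psi$ on the Rees modules, as one sees at $z=1$. Put
$$Q=RH_{M_0}\big/\big(\varphi(RH_{M_1})+z^kRH_{M_0}\big),$$
and let $Q'\subset Q$ be the image of $RH_{M_2}$. Both are finite-dimensional.

By Lemma 1.3(1) and right exactness, $\Theta(Q)$ is the target of the map in the proposition, and $RM_2\to\Theta(Q')$ is onto. By Lemma 1.3(2), $\Theta(Q')\to\Theta(Q)$ is injective. Therefore $\mathcal J=\Theta(Q')$, and $\mathcal J/z\mathcal J=\Theta(Q'/zQ')$ is of Hodge type. ∎

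## 2. Logarithmic modules

In §§2 and 3, $Y$ is a smooth connected projective variety of dimension $d\ge1$, $D=\sum D_i$ is a simple normal crossing divisor, and $U=Y\setminus D$. A finite group $G$ acts on $(Y,D)$.

Fix once and for all a $\mathbb Q$-subspace $\Lambda\subset\mathbb C$ with $\mathbb C=\mathbb Q\oplus\Lambda$. A *$\Lambda$-connection* is a vector bundle on $Y$ with an integrable connection, logarithmic along $D$, whose residues have all their eigenvalues in $\Lambda$.

### 2.a. Direct images

A *logarithmic module* is a coherent graded $\mathcal O_Y[z]$-module $\mathcal N$ with an integrable $\mathbb C[z]$-linear map $\nabla:\mathcal N\to\Omega^1_Y(\log D)\otimes\mathcal N$ of degree one, satisfying $\nabla(fs)=z\,df\otimes s+f\nabla s$. We allow $z$-torsion, so these objects form an abelian category. Those killed by $z$ are the graded logarithmic Higgs sheaves.

Let $\pi:Y\to X$ be a morphism and put $u=\pi|_U$. Define
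$$\Phi_*(\mathcal N)=\mathbf R\pi_*\big(\Omega_Y^{d+\bullet}(\log D)\otimes\mathcal N\otimes_{\pi^{-1}\mathcal O_X[z]}\pi^{-1}R_X\big),\qquad\Phi_!(\mathcal N)=\Phi_*(\mathcal N(-D)),$$
graded so that the differentials have degree zero. These are direct images of complexes of coherent induced $R_Y$-modules, so they have $R_X$-coherent cohomology (cf. [Sa88, §2.3], and [Sab, §1.4] for the formalism with $z$-torsion). Both functors send short exact sequences to distinguished triangles. There is a natural map $\Phi_!\to\Phi_*$.

If $V=\mathcal N/(z-1)\mathcal N$ is a $\Lambda$-connection then, functorially in $V$,
$$\big[\Phi_!(\mathcal N)\to\Phi_*(\mathcal N)\big]_{z=1}=\big[u_!(V|_U)\to u_*(V|_U)\big],\tag{2.1}$$
where the right-hand side is the canonical map between direct images of $\mathcal D$-modules. This is the usual logarithmic comparison theorem [De70, EV86]. It applies because $\Lambda$ is a group containing no nonzero integer. Indeed, it suffices to treat $\pi=\mathrm{id}$. Locally in the analytic topology, $V$ is then an extension of connections $x^\alpha$ with $\alpha_i\in\Lambda$. In one variable, $\mathcal D/\mathcal D(x\partial_x-\alpha)$ and $\mathcal D/\mathcal D(x\partial_x-\alpha+1)$ are the $!$-extension and the $*$-extension of $x^\alpha$.

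### 2.b. Variations

By a *variation* we mean an object $W$ of $\mathrm{MHM}(U)$ whose underlying module is a connection with unipotent local monodromy along $D$. Equivalently, $W$ is an admissible variation of mixed Hodge structure with such monodromy [Sa90, 3.27]. Variations are stable under subquotients, extensions and $H\otimes-$.

Let $\rho W$ be the Rees module of Deligne's canonical extension of $W$, for its Hodge filtration. It is a logarithmic module. We use two known facts.

**(V1)** The module $\rho W$ is locally free over $\mathcal O_Y[z]$. The functor $\rho$ is exact and commutes with $\mathcal Hom$ [Ka].

**(V2)** For every $\pi$ and $i$, one has $\mathcal H^i\Phi_*(\rho W)=R(\mathcal H^iu_*W)$ and $\mathcal H^i\Phi_!(\rho W)=R(\mathcal H^iu_!W)$, compatibly with (2.1). This combines the filtered logarithmic comparison theorem [Sa90, 3.11] with the strictness of projective direct images [Sa90, 2.14].

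For a variation $W$ and a logarithmic module $\mathcal N$, consider the graded $\mathbb C[z]$-modules
$$\mathbb E^i(W,\mathcal N)=\mathbb H^i\big(Y,\Omega_Y^\bullet(\log D)\otimes\mathcal Hom_{\mathcal O_Y[z]}(\rho W,\mathcal N)\big).$$
By (V1) they have long exact sequences in $\mathcal N$. The degree zero part of $\mathbb E^0$ is $\operatorname{Hom}(\rho W,\mathcal N)$. By (V2) with $X$ a point, $\mathbb E^i(W,\rho W')=R\operatorname{Ext}^i_{\mathcal D}(W,W')$. These modules have no $z$-torsion, so
$$\mathbb E^i(W,\rho W'/z^k)=R\operatorname{Ext}^i_{\mathcal D}(W,W')/z^k .\tag{2.2}$$

### 2.c. The category $\mathcal B$

Let $\mathcal B$ be the full subcategory of logarithmic modules that are finite successive extensions of modules $\rho S/z$, with $S$ a simple variation. By (V1), it contains $\rho W/z^k$ for every variation $W$.

**Lemma 2.3.** *The category $\mathcal B$ is stable under kernels, cokernels and extensions.*

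*Proof.* Let $S,S'$ be simple variations and put $H=\operatorname{Hom}_{\mathcal D}(S,S')$. By (2.2), $\operatorname{Hom}(\rho S/z,\rho S'/z)=\operatorname{gr}^F_0H$. If this space is nonzero, then $H$ is one-dimensional and the evaluation $H\otimes S\to S'$ is an isomorphism of variations. A generator of $H$ therefore induces an isomorphism $\rho S\to\rho S'$. Now apply §0.4. ∎

**Proposition 2.4 (Presentation by variations).** *Let $\mathcal N\in\mathcal B$ be $G$-equivariant and killed by $z^k$. There exist $G$-equivariant variations $W_0,W_1$, a $G$-invariant element $h\in F_0\operatorname{Hom}_{\mathcal D}(W_1,W_0)$, and an equivariant exact sequence*
$$\rho W_1/z^k\xrightarrow{\ h\ }\rho W_0/z^k\longrightarrow\mathcal N\longrightarrow0 .$$

*Proof.* *First step.* For every variation $W$ and every $\mathcal N\in\mathcal B$, there is an epimorphism of variations $W'\to W$ such that $\mathbb E^1(W,\mathcal N)\to\mathbb E^1(W',\mathcal N)$ is zero.

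If $\mathcal N=\rho S/z$, take for $W'$ the universal extension of $W$ by $S$ and use (2.2). In general argue by induction on the length. Given $0\to\mathcal N'\to\mathcal N\to\mathcal N''\to0$, first choose $W''\to W$ that works for $\mathcal N''$. The image of $\mathbb E^1(W,\mathcal N)$ in $\mathbb E^1(W'',\mathcal N)$ then comes from $\mathbb E^1(W'',\mathcal N')$. Now choose $W'\to W''$ that works for $\mathcal N'$.

*Second step.* Every $\mathcal N\in\mathcal B$ is a quotient of some $\rho W$.

This is clear in length one. For an extension as above, choose surjections $\rho W'\to\mathcal N'$ and $\rho W''\to\mathcal N''$ by induction. The obstruction to lifting the second one to $\mathcal N$ lies in $\mathbb E^1(W'',\mathcal N')$. By the first step it vanishes after replacing $W''$ with a variation that surjects onto it. Then $\rho(W'\oplus W'')$ maps onto $\mathcal N$. If $\mathcal N$ is equivariant, we get an equivariant surjection by replacing $W$ with $\bigoplus_{g\in G}g^*W$.

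*Third step.* Choose an equivariant surjection $\rho W_0/z^k\to\mathcal N$. Its kernel is in $\mathcal B$ by Lemma 2.3, so it is the image of an equivariant map $\rho W_1\to\rho W_0/z^k$. By (2.2) with $i=0$, this map lifts to an element of $F_0\operatorname{Hom}_{\mathcal D}(W_1,W_0)$. Averaging over $G$ gives $h$. ∎

**Lemma 2.5.** *Assume that $u:U\to X$ is affine and quasi-finite, and let $\Phi$ be $\Phi_*$ or $\Phi_!$.*

1. *On $\mathcal B$, the functor $\Phi$ has cohomology in degree zero only, and is exact.*
2. *Let $\mathcal V$ be a logarithmic module without $z$-torsion such that $\mathcal V/z\in\mathcal B$. Then $\Phi(\mathcal V)$ is concentrated in degree zero and has no $z$-torsion, and $\Phi(\mathcal V)/z^k=\Phi(\mathcal V/z^k)$ for all $k$.*

*Proof.* The functors $u_*$ and $u_!$ are exact on holonomic modules. So for a variation $S$, (V2) shows that $\Phi(\rho S)$ is concentrated in degree zero and has no $z$-torsion. Hence $\Phi(\rho S/z)$ is concentrated in degree zero, and (1) follows.

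For (2), each $\mathcal V/z^k$ lies in $\mathcal B$. By (1) and the long exact sequence, $z$ is surjective on $\mathcal H^i\Phi(\mathcal V)$ for $i\ne0$. These modules therefore vanish (§0.1). The long exact sequence for $z^k$ then gives the other assertions. ∎

## 3. The limit of a $\Lambda$-connection

**Proposition 3.1.** *Let $V$ be a $G$-equivariant $\Lambda$-connection. There is a finite $G$-invariant filtration $F$ of $V$ by coherent subsheaves, with $\nabla F_pV\subset\Omega^1_Y(\log D)\otimes F_{p+1}V$, such that $\operatorname{gr}^FV\in\mathcal B$.*

### 3.a. Results of C. Simpson, A. Langer and T. Mochizuki

Slopes are taken with respect to a $G$-invariant ample class $\eta$. Conditions on $\mathrm{ch}_2$ are empty when $d=1$.

**Theorem 3.2** ([Si10]; [La14, Th. 5.5]). *A slope semistable logarithmic connection has a canonical Griffiths transverse filtration whose graded Higgs sheaf is torsion-free and slope semistable.*

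This filtration is obtained from the trivial one by repeated modification along maximal destabilizing subsheaves. It is therefore $G$-invariant when the connection is $G$-equivariant.

**Theorem 3.3** ([Si90] for $d=1$; [Mo, Chap. 6, 9 and 10]). *Let $E$ be a reflexive, slope stable logarithmic Higgs sheaf of slope zero.*

1. *One has $\mathrm{ch}_2(E)\,\eta^{d-2}\le0$.*
2. *If equality holds, $E$ is locally free.*
3. *If equality holds and $E$ is graded, then $E\simeq\rho S/z$ for a simple variation $S$.*

This is the case of the trivial parabolic structure in the quoted results. Part (1) is the Bogomolov–Gieseker inequality combined with the Hodge index theorem. Parts (2) and (3) come from the adapted pluriharmonic metric, which defines a polarized variation of Hodge structure when $E$ is graded. Its local monodromies are unipotent because the parabolic weights vanish and the residues of the Higgs field are nilpotent.

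### 3.b. Chern classes

**Lemma 3.4.** *A $\Lambda$-connection $V$ is slope semistable, and $c_1(V)=0$ and $\mathrm{ch}_2(V)\,\eta^{d-2}=0$ in rational cohomology.*

*Proof.* Let $\Gamma_i$ be the residue along $D_i$. We use the expression of Chern classes by residues [EV86, App. B]. The class $c_1(V)=-\sum\operatorname{tr}(\Gamma_i)[D_i]$ lies both in $H^2(Y,\mathbb Q)$ and in $H^2(Y,\mathbb Q)\otimes\Lambda$, so it is zero. The same argument applies to the determinant of any saturated subsheaf stable under $\nabla$. This gives semistability.

For $\mathrm{ch}_2$, cut by general hyperplanes to reduce to $d=2$. Let $V_{i,\alpha}\subset V|_{D_i}$ be the generalized $\alpha$-eigenbundle of $\Gamma_i$, and let $r_{i,\alpha}$ be its rank. The residues commute at the crossing points of $D$. Put
$$\beta_{i,\alpha}=\alpha\,r_{i,\alpha}\,D_i^2+\sum_{j\ne i}\ \sum_{q\in D_i\cap D_j}\operatorname{tr}\big(\Gamma_j\,|\,V_{i,\alpha}(q)\big)\ \in\Lambda .$$
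The residue formula reads
$$2\,\mathrm{ch}_2(V)=\sum_i\operatorname{tr}(\Gamma_i^2)D_i^2+\sum_{i\ne j}\ \sum_{q\in D_i\cap D_j}\operatorname{tr}(\Gamma_i\Gamma_j)(q)=\sum_{i,\alpha}\alpha\,\beta_{i,\alpha}.$$
It is enough to show that each $\beta_{i,\alpha}$ is an integer, since it is then zero.

By integrability, the operator $V|_{D_i}\to\Omega^1_Y(\log D)\otimes V|_{D_i}$ induced by $\nabla$ preserves $V_{i,\alpha}$. Let $s\ne0$ be a rational section of $\det V_{i,\alpha}$. Let $x$ be a rational function on $Y$ with divisor $D_i+\Delta$, where $\Delta$ does not contain $D_i$. Then
$$\nabla s/s-\alpha\,r_{i,\alpha}\,dx/x$$
has no residue along $D_i$, so it is a rational $1$-form on the curve $D_i$. Since $\Delta\cdot D_i=-D_i^2$, the sum of its residues is $\deg V_{i,\alpha}+\beta_{i,\alpha}$. Hence $\beta_{i,\alpha}=-\deg V_{i,\alpha}$. ∎

### 3.c. Proof of Proposition 3.1

By Lemma 3.4, Theorem 3.2 applies to $V$. Let $F$ be the resulting filtration, and put $\mathcal V=RV$ and $E=\mathcal V/z\mathcal V$. Forget the grading for the moment. Choose a filtration of $E$ by Higgs subsheaves whose quotients $E_j$ are torsion-free and stable of slope zero.

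*Local freeness* (compare [La22, §§1–2]). Put $Q_j=E_j^{\vee\vee}/E_j$, and let $\delta_j\ge0$ be the degree of its cycle in codimension two. The sheaves $E$ and $V$ have the same Chern character, so
$$0=\mathrm{ch}_2(E)\,\eta^{d-2}=\sum_j\big(\mathrm{ch}_2(E_j^{\vee\vee})\,\eta^{d-2}-\delta_j\big).$$
By Theorem 3.3(1), all the numbers $\mathrm{ch}_2(E_j^{\vee\vee})\,\eta^{d-2}$ and $\delta_j$ vanish. So $E_j^{\vee\vee}$ is locally free by Theorem 3.3(2), and $Q_j$ is supported in codimension at least three.

Suppose that some $Q_j$ is nonzero, and let $y$ be a generic point of the union of their supports. Let $\mathfrak m$ be the maximal ideal of the local ring of $Y\times\mathbb A^1$ at $(y,0)$, and localize all sheaves there. Since $y$ has codimension at least three,
$$H^0_{\mathfrak m}(E_j)=H^2_{\mathfrak m}(E_j)=0,\qquad H^1_{\mathfrak m}(E_j)=Q_{j,y}.$$
It follows that $H^0_{\mathfrak m}(E)=H^2_{\mathfrak m}(E)=0$ and $H^1_{\mathfrak m}(E)\ne0$.

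On the punctured spectrum, $\mathcal V$ is locally free. This is clear where $z\ne0$. Where $z=0$ it holds because $E$ is locally free there and $z$ is injective on $\mathcal V$. By local duality, $H^1_{\mathfrak m}(\mathcal V)$ and $H^2_{\mathfrak m}(\mathcal V)$ therefore have finite length.

Now use the long exact sequence of $0\to\mathcal V\xrightarrow{z}\mathcal V\to E\to0$. It shows that $z$ is injective on $H^1_{\mathfrak m}(\mathcal V)$ and surjective on $H^2_{\mathfrak m}(\mathcal V)$. Both modules thus vanish, and so does $H^1_{\mathfrak m}(E)$. This is a contradiction. Hence every $E_j$ is a stable Higgs bundle with $\mathrm{ch}_2(E_j)\,\eta^{d-2}=0$.

*The grading.* A nonzero map between stable Higgs bundles of slope zero is an isomorphism. By §0.4, their successive extensions form an abelian category, which contains $E$. Let $\Sigma$ be the socle of $E$ in this category, and write $\Sigma=\bigoplus_aT_a\otimes\operatorname{Hom}(T_a,\Sigma)$ with the $T_a$ stable and pairwise non-isomorphic. Each $T_a$ is isomorphic to some $E_j$.

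For $t\in\mathbb C^*$, the grading gives an isomorphism $(E,\theta)\simeq(E,t\theta)$, where $\theta$ is the Higgs field. These two Higgs bundles have the same subobjects, so $\Sigma$ is graded. Rescaling $\theta$ then defines an action of $\mathbb C^*$ on the finite set of classes of the $T_a$, and such an action is trivial. Hence each $T_a$ admits a grading ([Si92, Lemma 4.1]; [La14, §3] in the logarithmic case).

With these gradings, $\Sigma$ is a direct sum of shifts of the $T_a$. By Theorem 3.3(3), $\Sigma\in\mathcal B$. Repeating the argument with $E/\Sigma$, we get $E\in\mathcal B$. ∎

## 4. Proof of the Main Theorems

### 4.a. Reduction to a simple module

Every regular holonomic module extends to a smooth completion of $X$, and being of Hodge type is preserved by restriction to an open set. We may therefore assume that $X$ is complete.

Let $0\to M'\to M\to M''\to0$ be exact, and let $F',F''$ be good filtrations of $M',M''$. Choose a good filtration $\widetilde F$ of $M$ with image $F''$. Its trace on $M'$ is good, so there is an integer $a$ with $\widetilde F_p\cap M'\subset F'_{p+a}$ for all $p$. The good filtration $F_p=\widetilde F_p+F'_{p+a}$ induces $F''$ on $M''$ and a shift of $F'$ on $M'$. Thus $\operatorname{gr}M$ is an extension of $\operatorname{gr}M''$ by a shift of $\operatorname{gr}M'$.

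It is therefore enough to prove Main Theorem 2 for $M$ simple. Then $M$ is the image of $\iota_!L\to\iota_*L$, where $\iota:U_0\to X$ is a locally closed embedding of a smooth connected affine variety and $L$ is an irreducible regular connection. Shrinking $U_0$ does not change this image. If $U_0$ is a point, $M$ underlies a Hodge module. So we assume $\dim U_0\ge1$.

### 4.b. Construction of the filtration

Choose a smooth projective compactification $Y_0$ of $U_0$, with simple normal crossing boundary $D_0$, to which $\iota$ extends. The group $\mathbb C^*/\exp(2\pi i\Lambda)\simeq\mathbb Q/\mathbb Z$ is torsion. So there is an integer $e\ge1$ such that the $e$-th powers of all eigenvalues of the local monodromies of $L$ along $D_0$ lie in $\exp(2\pi i\Lambda)$.

By Kawamata's lemma [EV92, 3.19], there is a smooth finite covering of $Y_0$ on which every component of $D_0$ pulls back to $e$ times a divisor. Take its Galois closure, with group $G$. Shrink $U_0$ to an affine open set over which this closure is étale, and let $p:U\to U_0$ be the resulting covering. Equivariant resolution gives a projective pair $(Y,D)$ as in §2, with $U=Y\setminus D$, and a $G$-invariant morphism $\pi:Y\to X$ extending $u=\iota\circ p$. The map $u$ is affine and quasi-finite.

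Each local monodromy of $p^*L$ along $D$ is a product of commuting local monodromies of $L$, with exponents divisible by $e$. Its eigenvalues thus lie in $\exp(2\pi i\Lambda)$. Since $\Lambda$ injects into $\mathbb C/\mathbb Z$, the connection $p^*L$ has a unique extension to a $\Lambda$-connection $V$ [De70, II.5.4]. By uniqueness, $V$ is $G$-equivariant.

Let $\mathcal V$ be the Rees module of the filtration given by Proposition 3.1. Put
$$\mathcal M_!=\Phi_!(\mathcal V)^G,\qquad\mathcal M_*=\Phi_*(\mathcal V)^G,\qquad\mathcal I=\operatorname{im}(\mathcal M_!\to\mathcal M_*).$$
By Lemma 2.5, these are coherent graded $R_X$-modules without $z$-torsion. We have $(p_*p^*L)^G=L$, so by (2.1) the restriction of $\mathcal M_!\to\mathcal M_*$ to $z=1$ is $\iota_!L\to\iota_*L$. Hence $\mathcal I$ is the Rees module of a good filtration of $M$.

### 4.c. End of the proof of Main Theorem 2

We must show that $\mathcal I/z\mathcal I$ is of Hodge type. The module $\mathcal M_*/\mathcal I$ is coherent, so its $z$-torsion is killed by $z^{k-1}$ for some $k\ge1$. Then $\mathcal I\cap z^k\mathcal M_*\subset z\mathcal I$. If $\mathcal J$ denotes the image of $\mathcal I$ in $\mathcal M_*/z^k$, we get
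$$\mathcal I/z\mathcal I=\mathcal J/z\mathcal J .$$

Put $\mathcal N=\mathcal V/z^k$, an equivariant object of $\mathcal B$. By Lemma 2.5(2), $\mathcal J$ is the image of $\Phi_!(\mathcal N)^G\to\Phi_*(\mathcal N)^G$. Choose $W_0,W_1,h$ for $\mathcal N$ as in Proposition 2.4, and consider the mixed Hodge modules
$$M_0=(u_*W_0)^G,\qquad M_1=(u_*W_1)^G,\qquad M_2=(u_!W_0)^G .$$

Let $\psi:M_2\to M_0$ be the canonical map. It is a morphism of mixed Hodge modules, so it lies in $F_0\operatorname{Hom}_{\mathcal D}(M_2,M_0)$.

Let $\varphi:M_1\to M_0$ be the map induced by $u_*h$. Applying $u_*$ to the evaluation morphism, and using (H2) and (H3), we see that
$$u_*:\operatorname{Hom}_{\mathcal D}(W_1,W_0)\to\operatorname{Hom}_{\mathcal D}(u_*W_1,u_*W_0)$$
is a morphism of mixed Hodge structures. Since $M_j$ is a direct summand of $u_*W_j$ in $\mathrm{MHM}(X)$ for $j=0,1$, it follows that $\varphi\in F_0\operatorname{Hom}_{\mathcal D}(M_1,M_0)$.

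Now apply the exact functors $\Phi_*(-)^G$ and $\Phi_!(-)^G$ to the presentation of $\mathcal N$, and use (V2) and Lemma 2.5. The map induced by $h$ on Rees modules is $\varphi$, because this is so at $z=1$. We obtain
$$\Phi_*(\mathcal N)^G=RM_0\big/\big(\varphi(RM_1)+z^kRM_0\big)$$
and a surjection $RM_2\to\Phi_!(\mathcal N)^G$. By naturality of $\Phi_!\to\Phi_*$, the composite $RM_2\to\Phi_*(\mathcal N)^G$ is induced by $\psi$. So $\mathcal J$ is the module of Proposition 1.1, and $\mathcal J/z\mathcal J$ is of Hodge type. ∎

### 4.d. Proof of Main Theorem 1 and of the Corollary

Take $F$ as in Main Theorem 2, and let $\operatorname{gr}S_1,\dots,\operatorname{gr}S_l$ be the successive quotients of $\operatorname{gr}^FM$.

By [Sa88, 5.1.13], $\mathcal Ext^i(\operatorname{gr}S_j,\mathcal O_{T^*X})=0$ for $i\ne n$. This vanishing is stable under extensions, which proves Main Theorem 1.

Cycles are additive, so $M$ and $\bigoplus S_j$ have the same characteristic cycle. After tensoring the $S_j$ with one-dimensional complex Hodge structures, they all have the same weight. This gives part (1) of the Corollary.

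The complex $\operatorname{gr}_p^F\mathrm{DR}\,M$ depends only on the graded module $\operatorname{gr}^FM$, and is an exact functor of it. Part (2) therefore follows from the Kodaira–Saito vanishing theorem for the $S_j$ [Sa90, 2.33]. ∎

## References

[Bj] J.-E. Björk, *Analytic $\mathcal D$-modules and applications*, Kluwer, 1993.

[BSY] P. Bressler, M. Saito and B. Youssin, Filtered perverse complexes, *Math. Res. Lett.* 5 (1998).

[De70] P. Deligne, *Équations différentielles à points singuliers réguliers*, Lecture Notes in Math. 163, Springer, 1970.

[De87] P. Deligne, Un théorème de finitude pour la monodromie, in *Discrete groups in geometry and analysis*, Progr. Math. 67, Birkhäuser, 1987.

[EV86] H. Esnault and E. Viehweg, Logarithmic de Rham complexes and vanishing theorems, *Invent. Math.* 86 (1986).

[EV92] H. Esnault and E. Viehweg, *Lectures on vanishing theorems*, Birkhäuser, 1992.

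[ES] P. Eyssidieux and C. Simpson, Variations of mixed Hodge structure attached to the deformation theory of a complex variation of Hodge structures, *J. Eur. Math. Soc.* 13 (2011).

[Ga] P. Gabriel, Des catégories abéliennes, *Bull. Soc. Math. France* 90 (1962).

[Ha] R. Hain, The Hodge de Rham theory of relative Malcev completion, *Ann. Sci. École Norm. Sup.* 31 (1998).

[Ka] M. Kashiwara, A study of variation of mixed Hodge structure, *Publ. RIMS* 22 (1986).

[LSZ] G. Lan, M. Sheng and K. Zuo, Semistable Higgs bundles, periodic Higgs bundles and representations of algebraic fundamental groups, *J. Eur. Math. Soc.* 21 (2019).

[La14] A. Langer, Semistable modules over Lie algebroids in positive characteristic, *Doc. Math.* 19 (2014); arXiv:1311.2794.

[La22] A. Langer, Nearby cycles and semipositivity in positive characteristic, *J. Eur. Math. Soc.* 24 (2022); arXiv:1902.05745.

[Mo] T. Mochizuki, *Kobayashi–Hitchin correspondence for tame harmonic bundles and an application*, Astérisque 309, 2006; arXiv:math/0411300.

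[Ri] C. M. Ringel, Representations of $K$-species and bimodules, *J. Algebra* 41 (1976).

[Sab] C. Sabbah, *Polarizable twistor $\mathcal D$-modules*, Astérisque 300, 2005.

[Sa88] M. Saito, Modules de Hodge polarisables, *Publ. RIMS* 24 (1988).

[Sa90] M. Saito, Mixed Hodge modules, *Publ. RIMS* 26 (1990).

[Sa90b] M. Saito, Extension of mixed Hodge modules, *Compositio Math.* 74 (1990).

[Si90] C. Simpson, Harmonic bundles on noncompact curves, *J. Amer. Math. Soc.* 3 (1990).

[Si92] C. Simpson, Higgs bundles and local systems, *Publ. Math. IHÉS* 75 (1992).

[Si10] C. Simpson, Iterated destabilizing modifications for vector bundles with connection, *Contemp. Math.* 522 (2010).
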